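\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}\newtheorem{df}[thm]{Definition}
\theoremstyle{definition}\newtheorem{exm}[thm]{Example}

\renewcommand{\phi}{\varphi}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\cost}{\operatorname{cost}}

\title{The number of generators of topological full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

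\begin{document}
\maketitle
\begin{abstract}
Matui showed that the commutator subgroup of the topological full group of a minimal subshift is finitely generated. We prove that it is generated by an element of order two and an element of order three. More generally, for a minimal expansive groupoid $\G$ with comparison, the least number of generators of the alternating full group is $\lfloor\cost(\G)\rfloor+1$, and we obtain an exact formula for every larger subgroup of the full group. In the case of cost one, any finitely many nontrivial elements of the alternating full group have a common generating partner.
\end{abstract}

\section{Introduction}
Topological full groups $[[\phi]]$ of Cantor minimal systems $(X,\phi)$ were studied by Giordano, Putnam and Skau \cite{GPS} as invariants of flip conjugacy. Matui \cite{M1} proved that the commutator subgroup $D([[\phi]])$ is simple, and that it is finitely generated exactly when $(X,\phi)$ is a subshift. Nekrashevych \cite{N} extended this to minimal \'etale groupoids $\G$: the full group $\F(\G)$ has a simple normal subgroup $\A(\G)$, which is finitely generated if $\G$ is expansive. The generating sets in these proofs grow with the alphabet, and small ones were found for particular subshifts \cite{M1,M2}. Much more is known for vigorous groups, such as Thompson's group $V$. Bleak, Elliott and Hyde \cite{BEH} proved that finitely generated simple vigorous groups are $2$-generated. Bleak, Donoven, Harper and Hyde \cite{BDHH} showed that the orders of the generators can be prescribed, and that every nontrivial element belongs to a generating pair. A vigorous group preserves no probability measure, so these theorems do not apply to $D([[\phi]])$.

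In this paper we compute the least number $d(\cdot)$ of generators, whether or not there are invariant measures. If $\G$ is minimal, expansive and has comparison, then
\[ d(\Gamma)\ =\ \max\{\lfloor\cost(\G)\rfloor+1,\ d(\Gamma/\A(\G))\}
\qquad\text{whenever }\A(\G)\leq\Gamma\leq\F(\G). \]
For every minimal subshift this gives
\[ d(D([[\phi]]))=2,\qquad d([[\phi]])=\max\{2,\ 1+\dim_{\Z_2}K^0(X,\phi)\otimes\Z_2\}. \]
The model for the formula is Le Ma\^itre's theorem \cite{LM} that the full group of an ergodic measure preserving equivalence relation of cost $c$ has $\lfloor c\rfloor+1$ \emph{topological} generators, and no fewer. There it is enough to generate a dense subgroup. Here every clopen set has to be recovered exactly from the generators, however large the entropy is.

The paper is arranged as follows. Section 2 fixes the terminology. Section 3 contains a criterion for a subgroup to contain $\A(\G)$. In Section 4 we prove, without assuming comparison, that $n\geq2$ elements which generate the groupoid and satisfy some relation can be changed modulo $\A(\G)$ so as to generate a group containing $\A(\G)$. In Section 5 we deduce the formula above. We also show that $\A(\G)$ has generators of orders $m_1,\dots,m_n$ whenever $\sum(1-1/m_i)>\cost(\G)$, and that this is sharp for principal groupoids. Section 6 deals with common generating partners. As a by-product, finitely generated simple vigorous groups have infinite uniform spread, which answers \cite[Question 13]{BDHH}. Section 7 gives examples.

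Comparison can fail for minimal actions \cite{BP}. We do not know whether the cost formula holds without it. In that generality we have only the characterization of $d(\Gamma)$ in Corollary \ref{general}.

\section{Preliminaries}
Throughout, $X$ is a Cantor set and $\G$ is a minimal second countable \'etale groupoid of germs on $X$, not necessarily Hausdorff. A \emph{bisection} always means a compact open one, and is regarded as a homeomorphism between clopen sets. We call its range a \emph{copy} of its domain. A clopen set is identified with its identity map. We write $\B(Y)$ for the set of bisections with domain and range in a clopen set $Y$. The full group $\F(\G)$ consists of the bisections from $X$ onto $X$, and $\F(\G|_Y)$ is regarded as a subgroup of it. An orbit is called \emph{free} if its points have trivial isotropy. Free orbits exist by Baire's theorem.

A \emph{tower} with base $B$ is a finite family $T=(\tau_i)_{i\in I}$ of bisections with common domain $B$ and disjoint ranges, called levels. A permutation $\pi$ of $I$ defines $\pi_T\in\F(\G)$, which sends $\tau_ix$ to $\tau_{\pi(i)}x$ and is trivial off the levels. The even permutations give a group $\Alt(T)$, and $\A(\G)$ is the group generated by the $3$-cycles of all towers. It is a simple normal subgroup of $\F(\G)$ \cite[Theorem 1.1]{N}.

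A \emph{castle} over $B$ covering $U$ is a finite family of towers whose bases partition $B$ and whose levels partition $U$. The points $\tau_ix$ form the \emph{column} of $x\in B$. We use two consequences of minimality. First, a nonempty clopen set $U$ contains the levels of a tower of any given height whose base is a neighborhood of a given point. Second, every tower with nonempty base $B$ and levels in $U$ extends to a castle over $B$ covering $U$.

Let $E$ be a finite subset of a free orbit and let $g_1,\dots,g_n\in\F(\G)$. Fix a point $x$ of the orbit and bisections $\tau_q$ with $\tau_qx=q$ for $q\in E$. Restricted to any small enough nonempty clopen set near $x$, they form a tower with $g_i\tau_q=\tau_{g_iq}$ whenever $q,g_iq\in E$. We say that this tower is \emph{modelled on} $E$.

A clopen set is \emph{even} if it is the disjoint union of a clopen set and a copy of it. Every nonempty clopen set contains a nonempty even one.

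\begin{lem}\label{parity}
\begin{enumerate}
\item Transpositions of towers with the same base are congruent modulo $\A(\G)$. Hence transpositions are central modulo $\A(\G)$, and all permutations of a tower with even base belong to $\A(\G)$.
\item If $\beta$ is a bisection and $E$ is a copy of $\dom\beta$ disjoint from $\dom\beta\cup\ran\beta$, then $\beta$ extends to an element of $\A(\G)$ supported in the union of these three sets.
\end{enumerate}
\end{lem}
\begin{proof}
(1) After subdividing the base, there is a third transposition with the same base which is disjoint from the two given ones. Its product with either of them is an even permutation of a tower of height four.

(2) Exchange $\dom\beta$ with $E$, then exchange $E$ with $\ran\beta$, and apply (1).
\end{proof}

A set $\Sigma$ of bisections \emph{generates $\G$} if every element of $\G$ is a product of germs of members of $\Sigma$ and their inverses. Let $\B[\Sigma]$ be the smallest set of bisections which contains $\Sigma$ and is closed under products, inverses, disjoint unions and differences of clopen sets.

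\begin{df}
$\G$ is \emph{expansive} if $\B[\Sigma]=\B(X)$ for some finite $\Sigma$.
\end{df}
This is a reformulation of the definition in \cite[Section 5]{N}. The groupoid of germs of a minimal subshift over a finitely generated group is expansive. Conversely, let $\A(\G)\leq\Gamma\leq\F(\G)$. Then $\Gamma$ generates $\G$, and the $\Gamma$-translates of any nontrivial clopen set separate points. So $\Gamma$ can be finitely generated only if $\G$ is expansive.

\begin{lem}\label{closure}
Let $Y$ be a nonempty clopen set.
\begin{enumerate}
\item Let $\theta_1=Y,\theta_2,\dots,\theta_r$ be bisections with ranges in $Y$ whose domains partition $X$. If $\B[\Sigma]=\B(X)$, then $\B[\theta_i\sigma\theta_j^{-1}:\sigma\in\Sigma,\ 1\leq i,j\leq r]=\B(Y)$. In particular, expansiveness passes to $\G|_Y$.
\item If $\Sigma$ generates $\G$ and $\B[\Sigma]$ contains all clopen subsets of $Y$, then $\B[\Sigma]=\B(X)$.
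\item If $\G$ is expansive and $\Sigma$ generates $\G$, then $\B[\Sigma\cup\cP]=\B(X)$ for some finite clopen partition $\cP$ of $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The bisections $\gamma$ for which all $\theta_i\gamma\theta_j^{-1}$ lie in the left hand side are closed under the four operations. So every $\gamma$ has this property. Take $i=j=1$.

(2) By minimality $\B[\Sigma]$ contains all clopen sets, and every bisection is a disjoint union of restrictions of words in $\Sigma$.

(3) By (2), a finite set witnessing expansiveness is obtained from $\Sigma$ and finitely many clopen subsets of $Y$.
\end{proof}

Let $M(\G)$ be the set of invariant probability measures. Inequalities involving $\mu$ are understood to hold for all $\mu\in M(\G)$. The measure of a nonempty clopen set is bounded below uniformly in $\mu$, and every point has neighborhoods of uniformly small measure.

We say that $\G$ has \emph{comparison} if a nonempty clopen set $V$ contains a copy of the clopen set $U$ whenever $\mu(U)<\mu(V)$. It then contains disjoint copies of $U_1,\dots,U_r$ whenever $\sum\mu(U_i)<\mu(V)$. The invariant measures of $\G|_Y$ are the normalized restrictions of those of $\G$, so comparison passes to $\G|_Y$. Comparison holds for minimal $\Z$-actions \cite{GW}, for all minimal Cantor actions of countable amenable groups \cite{GL}, and for all minimal topologically amenable Hausdorff groupoids in our class \cite{LMW}.

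\begin{lem}\label{small}
If $\G$ has comparison, then $\F(\G)=\A(\G)\F(\G|_V)$ for every nonempty clopen set $V$.
\end{lem}
\begin{proof}
Let $g\in\F(\G)$. By Lemma \ref{parity} (2) we may assume that $g$ is trivial on a nonempty clopen set $V_0\subset V$ with $4\mu(V_0)<\mu(V)$. Partition $X\setminus V$ into clopen sets $E_1,\dots,E_r$ with $4\mu(E_l)<\mu(V)$. Choose nonempty clopen sets $V_0\supsetneq V_1\supsetneq\dots\supsetneq V_r$.

Suppose that $g$ is trivial on $E_1\cup\dots\cup E_{l-1}\cup V_{l-1}$. The set $V\setminus(gE_l\cup V_l)$ is nonempty and has measure larger than $\mu(E_l)$, so it contains a copy of $E_l$. Lemma \ref{parity} (2), applied to $g^{-1}|_{gE_l}$, gives $a\in\A(\G)$ such that $ag$ is trivial on $E_1\cup\dots\cup E_l\cup V_l$. We conclude by induction.
\end{proof}

The next definition and lemma are clopen versions of the cost of Levitt and Gaboriau and of the induction formula in \cite{Ga}.

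\begin{df}
For a finite family $\Phi$ of bisections, put $\|\Phi\|_\mu=\sum_{\beta\in\Phi}\mu(\dom\beta)$. For expansive $\G$, we let $\cost(\G)$ be the infimum of the numbers $t\geq1$ such that some finite $\Phi$ generating $\G$ satisfies $\|\Phi\|_\mu\leq t$ for all $\mu\in M(\G)$. Thus $\cost(\G)=1$ if $M(\G)$ is empty.
\end{df}

\begin{lem}\label{induce}
Let $\Phi$ be a finite family generating $\G$ and let $B$ be a nonempty clopen set. Then $\G|_B$ is generated by a finite family $\Psi$ with $\|\Psi\|_\mu=\|\Phi\|_\mu-1+\mu(B)$. Consequently, if $\mu(B)\geq b>0$, then $\cost(\G|_B)-1\leq(\cost(\G)-1)/b$.
\end{lem}
\begin{proof}
In the graph on $X$ defined by $\Phi$, the distance to $B$ is finite and locally constant. For each $x\notin B$ choose, in a locally constant way, an edge leading closer to $B$. These edges form a forest of total measure $1-\mu(B)$. Slide both ends of every other edge along the forest into $B$. The resulting edges generate $\G|_B$.
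\end{proof}

\section{A generation criterion}
We first show that a partition of any size can be stored in two bisections. As in Krieger's generator theorem, we encode the names of the columns of a tall castle. Here the code words are permutations.

\begin{lem}\label{code}
Let $\cP$ be a finite clopen partition of a nonempty clopen set $B$. There exist $e_1,e_2\in\B(B)$ such that $\cP\subset\B[B,e_1,e_2]$.
\end{lem}
\begin{proof}
Take a castle covering $B$ all of whose heights $m$ satisfy $m!\geq|\cP|^m$. Let $e_1$ send each level except the top one to the next level. The set $V=B\setminus\ran e_1$ of bottom points belongs to $\B[B,e_1]$, and so does the set $V_m\subset V$ of bottom points of columns of height $m$.

Fix an injection from $\cP^m$ into the permutations of $\{0,\dots,m-1\}$. For $x\in V_m$, let $\pi_x$ be the image of the $\cP$-name of $(x,e_1x,\dots,e_1^{m-1}x)$, and put $e_2e_1^ix=e_1^{\pi_x(i)}x$. The domain of $Ve_1^{-j}e_2e_1^iV_m$ is $\{x\in V_m:\pi_x(i)=j\}$. Therefore the set of $x\in V_m$ with any given name belongs to $\B[B,e_1,e_2]$. Every member of $\cP$ is a disjoint union of images of such sets under powers of $e_1$.
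\end{proof}

The commutator of overlapping $3$-cycles used in the next proof goes back to \cite[Lemma 5.3]{M1} and \cite[Section 3]{N}.

\begin{prop}\label{criterion}
Let $T=(\tau_i)_{i\in I}$ be a tower with nonempty base and $|I|\geq7$, and let $J\subset I$ have four elements. Let $H\leq\F(\G)$ satisfy the following.
\begin{enumerate}
\item $H$ contains $\Alt(T)$.
\item $H$ is generated by elements $g$ such that each $g\tau_j$, $j\in J$, is one of the $\tau_i$.
\item $\B[H\cup\{\ran\tau_i\}]=\B(X)$ for some $i\in I$.
\end{enumerate}
Then $H$ contains $\A(\G)$.
\end{prop}
\begin{proof}
Write $J=\{1,2,3,4\}$ and let $0\in I\setminus J$. We may assume that $\tau_0$ is the identity of the base $B$. Let $Y$ be the complement of the levels indexed by $J$, and put $H_0=H\cap\F(\G|_Y)$. By (1) and (2), $H$ is generated by $\Alt(T)$ and $H_0$. The set $\B[H_0\cup\{\tau_0,\dots,\tau_4\}]$ contains all $\tau_i$, hence $H$, so it equals $\B(X)$ by (3). Applying Lemma \ref{closure} (1) to $Y$ and the bisections $\tau_j^{-1}$, $j\in J$, we get
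\begin{equation}\label{eq:Y}
\B[\{h|_Y:h\in H_0\}\cup\{B\}]=\B(Y).
\end{equation}

For a bisection $\beta$ with $\dom\beta\subset B$ and $\ran\beta\subset Y$, let $c(\beta)$ be the $3$-cycle of the tower $(\tau_1,\tau_2,\beta)$ over $\dom\beta$. Put
\[ \cE=\{\beta:c(\beta)\in H\},\qquad
\cS=\{\gamma\in\B(Y):\gamma\cE\subset\cE\text{ and }\gamma^{-1}\cE\subset\cE\}. \]
Since $c(\beta\sqcup\beta')=c(\beta)c(\beta')$, the set $\cS$ is closed under the four operations. It contains $h|_Y$ for $h\in H_0$, because $hc(\beta)h^{-1}=c(h\beta)$.

It also contains $B$. Indeed, let $\beta\in\cE$, put $V=\beta^{-1}(B)$, and let $c'\in H$ be the $3$-cycle of $(\tau_0,\tau_3,\tau_4)$. On the tower $T'=(\tau_1,\tau_2,\beta,\tau_3\beta,\tau_4\beta)$ over $V$, the elements $c(\beta)$ and $c'$ act as $3$-cycles with one common level. Elsewhere their supports are disjoint. So the commutator subgroup of $\langle c(\beta),c'\rangle$ is $\Alt(T')$, which contains $c(\beta|_V)$.

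By \eqref{eq:Y} we have $\cS=\B(Y)$. As $\tau_0\in\cE$, every $c(\beta)$ lies in $H$. Now consider the $3$-cycle of an arbitrary tower. After subdividing its base and conjugating by $\Alt(T)$, we may assume that the tower is $(\beta_1,\beta_2,\beta_3)$, with base in $B$ and levels in $Y$. The elements $c(\beta_1),c(\beta_2),c(\beta_3)$ generate an alternating group of degree five containing this $3$-cycle.
\end{proof}

\section{Lifting generators}
Let $\Lambda=\langle s_1\rangle*\dots*\langle s_n\rangle$ be a free product of cyclic groups of orders $2\leq m_1\leq\dots\leq m_n\leq\infty$, and put
\[ \chi(\Lambda)=\sum_{i=1}^n(1-1/m_i). \]
In this section we assume $\chi(\Lambda)>1$. This means that $n\geq3$, or that $n=2$ and $m_2\geq3$. Then $\Lambda$ has a nonabelian free subgroup of finite index and no nontrivial finite normal subgroup. Hence finitely many nontrivial normal subgroups of $\Lambda$ always have a common element of infinite order. Put $r_i=m_i$ if $m_i<\infty$, and $r_i=3$ otherwise. Distances in $\Lambda$-sets refer to the Schreier graph. We will build $\Lambda$-sets by joining simple pieces, in the spirit of the coset diagrams of Higman and Conder \cite{C}.

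Let $x$ be a point of a $\Lambda$-set fixed by $s_i$. To \emph{grow an $s_i$-cycle at $x$} is to add new points, fixed by the other generators, which form one cycle of $s_i$ together with $x$. The cycle has length $r_i$ unless stated otherwise. Growth does not affect any step $v\mapsto s_jv$ with $s_jv\neq v$.

Let $\LL$ be the following two-sided chain. It has points $x_k$, $k\in\Z$. For even $k$ there is an $s_{n-1}$-cycle of length $r_{n-1}$ sending $x_k$ to $x_{k+1}$, and for odd $k$ there is an $s_n$-cycle of length $r_n$ doing so. These cycles meet only at the points $x_k$, and all other steps are trivial. A period of $\LL$ has $\ell=r_{n-1}+r_n-2$ points and contains a point fixed by $s_1$. The action commutes with the translation, so its image is virtually abelian. In particular it is not faithful.

\begin{lem}\label{omega}
Suppose that $w\in\Lambda\setminus\{1\}$ acts trivially on $\LL$. There is a transitive $\Lambda$-set $\Omega$, which agrees with one half of $\LL$ outside a finite set, such that every even finitary permutation of $\Omega$ is induced by a product of conjugates of $w^{\pm1}$.
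\end{lem}
\begin{proof}
Start with one point and read the normal form of $w$ from the right. For each syllable $s_i^a$, grow an $s_i$-cycle at the current point and move by $s_i^a$. If $m_i=\infty$, take the cycle longer than $|a|$. Then $w$ moves the initial point. From the last point, keep growing $s_{n-1}$-cycles and $s_n$-cycles alternately, so as to produce a tail which is one half of $\LL$. Let $y_0,y_1,\dots$ be corresponding $s_1$-fixed points in consecutive periods of the tail. Finally, grow an $s_1$-cycle at $y_0$. This defines $\Omega$, and $w$ induces a nontrivial finitary permutation of it.

We check that $z=s_1\cdots s_n$ is transitive on $\Omega$. Growing an $s_i$-cycle $\kappa$ at $x$ replaces $z$ by $u\kappa u^{-1}z$, where $u=s_1\cdots s_{i-1}$. So the new points are inserted consecutively into a cycle of $z$, just before $ux$. If at most one generator moves $x$, then $ux$ is $x$ or $zx$, and the new points are inserted next to $x$. Apart from the first and the final one, each growth took place at a point added by the preceding one. Hence all points added after a given stage lie in a single gap of the $z$-cycle of that stage. It follows that $z$ is transitive on the union, and the final growth preserves this.

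Next, $\Omega$ is primitive. An invariant equivalence relation other than equality has finitely many classes, since $z$ is transitive. There is $u\in\Lambda$ with $uy_k=y_{k+1}$ for all $k\geq0$, given by a path along the tail. So the class $\Delta$ of $y_0$ contains some $y_k$ with $k\geq1$, and is therefore $s_1$-invariant. Then $\Delta$ contains $s_1y_0$, which is fixed by all the other generators. Thus $\Delta=\Omega$.

A primitive group of infinite degree with a nontrivial finitary element contains the finitary alternating group \cite[Theorem 3.3D]{DM}. As the latter is simple and has trivial centralizer, it lies in the image of the normal closure of $w$.
\end{proof}

\begin{thm}\label{extend}
Let $\G$ be expansive and let $Y\neq X$ be a nonempty clopen set. Let $\rho:\Lambda\to\F(\G|_Y)$ be a non-injective homomorphism whose image generates $\G|_Y$. Then there is a homomorphism $\rho':\Lambda\to\F(\G)$, congruent to $\rho$ modulo $\A(\G)$, whose image contains $\A(\G)$. The order of $\rho'(s_i)$ is $m_i$ if that of $\rho(s_i)$ is.
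\end{thm}
\begin{proof}
\emph{Step 1: words.} Choose $w\in\ker\rho$ of infinite order acting trivially on $\LL$. Let $l$ be its length, and put $C=(2r_1+1)(2n+1)^l$ and $\bar w=w^{C!}$. Let $\Omega$ be constructed for $\bar w$ as in Lemma \ref{omega}. Fix a finite set, the \emph{head}, outside which the generators act as on $\LL$.

Choose finite sets $J\subset I\subset\Omega$ with $|J|=4$, $|I|\geq7$ and $s_iJ\subset I$ for all $i$. Write each even permutation of $I$ as a product of elements $u\bar w^{\pm1}u^{-1}$. Take $L$ so that all these $u$ have length at most $L$ and $I$ lies within distance $L$ of the head.

\emph{Step 2: finite $\Lambda$-sets.} Stop the growth of the tail after many periods. Call the point at which the next cycle would have been grown the \emph{end}. Add $K=2\ell+4$ \emph{extra} $s_1$-cycles, each passing through $r_1$ consecutive points $y_k$. We arrange that the head, the extra cycles and the end are at mutual distance greater than $L+3l$. Call the resulting $\Lambda$-set $W$.

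Mark a point $u_k$ on the $k$-th extra cycle, and put $v_k=s_1^{-1}u_k$. Let $W_j$ be $W$ with $2j$ further periods grown at the end. Then $|W_j|=|W|+2\ell j$, and the sign of $s_i$ on $W_j$ does not depend on $j$. The nontrivial steps which do not belong to the extra cycles will be called \emph{ordinary}. They connect $W$, and likewise $W_j$.

\emph{Step 3: the homomorphism.} Take a nonempty even set $B\subset Y$ in a small neighborhood of a point on a free orbit. We may assume that distinct points of $B$ have distance greater than $3l+2$ with respect to $\rho$, and that there is a castle over $B$ covering $X\setminus Y$ with all heights at least $|W|$. Identify a column of height $|W|+2\ell j+j'$, where $0\leq j'<2\ell$, with the union of $W_j$ and $j'$ fixed points. This gives a tower $(\tau_v)_{v\in W}$ with base $B$, and an action $\rho_0$ on $X$ extending $\rho$. Since $B$ is even and the signs are constant, $\rho_0\equiv\rho$ modulo $\A(\G)$.

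Let $t_1$ be the involution which, for each $x\in B$, exchanges $\tau_{u_1}x$ with $x$, and exchanges the $j'$ fixed points in the column of $x$ with $\tau_{u_6}x,\dots,\tau_{u_{5+j'}}x$. Define $\rho_1(s_1)=t_1\rho_0(s_1)t_1$ and $\rho_1(s_i)=\rho_0(s_i)$ for $i\neq1$. The ordinary steps are unchanged, and $\rho_1(s_1)\tau_{v_k}=t_1\tau_{u_k}$. So the groupoid generated by $\rho_1(\Lambda)$ contains the germs of $t_1$. It therefore contains the germs of $\rho_0(\Lambda)$, and hence $\G|_Y$. It also links every column to $B$, so it equals $\G$.

By Lemmas \ref{closure} (3) and \ref{code}, there are $e_1,e_2\in\B(B)$ with
\begin{equation}\label{eq:all}
\B[\rho_1(\Lambda)\cup\{B,e_1,e_2\}]=\B(X).
\end{equation}
Let $t_2$ exchange $\tau_{u_2}x$ with $\tau_{u_3}e_1x$ for $x\in\dom e_1$, and $\tau_{u_4}x$ with $\tau_{u_5}e_2x$ for $x\in\dom e_2$. Define $\rho'(s_1)=t_2\rho_1(s_1)t_2$ and $\rho'(s_i)=\rho_1(s_i)$ for $i\neq1$. Lemma \ref{parity} gives $\rho'\equiv\rho$. The assertion on orders holds because $\rho'(s_i)$ is conjugate to $\rho_0(s_i)$. It remains to verify the hypotheses of Proposition \ref{criterion} for $H=\rho'(\Lambda)$ and $T=(\tau_v)_{v\in I}$. Hypothesis (2) holds by the choice of $I$.

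\emph{Step 4: hypothesis (1).} Consider the following subsets of $X$, which we call \emph{clusters}.
\begin{itemize}
\item The end of a column.
\item An extra cycle in a column, together with the fixed point or the other extra cycle to which it is joined by $t_1$ or $t_2$, if there is one. For the first extra cycle in the column of $x$, we adjoin instead the points $x$ and $\rho(s_1)^{\pm1}x$.
\end{itemize}
A cluster has at most $2r_1+1$ points. The Schreier graphs of $\rho_0$ and $\rho'$ differ only inside clusters. Hence the clusters and the heads of the columns are at mutual distance greater than $3l$ for $\rho'$.

A point at distance greater than $l$ from all clusters and heads is fixed by $\rho'(w)$, because $w$ acts trivially on $Y$ and on $\LL$. Moreover, $\rho'(w)$ moves each point by distance at most $l$. So it preserves the $l$-neighborhood of each cluster, and this neighborhood has at most $C$ points. Consequently $\rho'(\bar w)$ is supported in the $l$-neighborhoods of the heads, where it permutes the levels $\tau_v$ as $\bar w$ permutes $\Omega$. By the choice of $L$, the same description by levels holds for the conjugates $u\bar wu^{-1}$ chosen in Step 1. Thus $\Alt(T)\leq H$.

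\emph{Step 5: hypothesis (3).} Fix $v\in I$ and put $\cS=\B[H\cup\{\ran\tau_v\}]$. The ordinary steps show that $\tau_{v'}\tau_v^{-1}\in\cS$ for all $v'\in W$. Since $\rho'(s_1)\tau_{v_1}$ is the identity of $B$, the set $\cS$ contains $B$ and all $\tau_{v'}$. Furthermore,
\[ \tau_{u_3}^{-1}\rho'(s_1)\tau_{v_2}=e_1,\qquad\tau_{u_5}^{-1}\rho'(s_1)\tau_{v_4}=e_2. \]
So $\cS$ contains $e_1$ and $e_2$, then $t_2$, and then $\rho_1(\Lambda)$. By \eqref{eq:all}, $\cS=\B(X)$.
\end{proof}

For free groups the restriction $Y\neq X$ can be removed. The result resembles Gasch\"utz's lemma on lifting generators of finite groups. By a \emph{relation} we mean a nontrivial element of the free group which evaluates to the identity.

\begin{thm}\label{lift}
Let $\G$ be expansive and let $n\geq2$. If $g_1,\dots,g_n\in\F(\G)$ generate $\G$ and satisfy a relation, then there exist $h_i\in g_i\A(\G)$ such that $\langle h_1,\dots,h_n\rangle$ contains $\A(\G)$.
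\end{thm}
\begin{proof}
Let $w$ be a relation and let $\Omega$ be a free orbit. Its Schreier graph is connected. Following $w$ from distant points, we find infinitely many disjoint cycles in this graph, possibly loops. We may assume that each contains a $g_j$-edge, for one fixed $j$.

Fix $o\in\Omega$, and replace each $g_i$ by the permutation which fixes $o$ and is the first return map on $\Omega\setminus\{o\}$. The new graph on $\Omega\setminus\{o\}$ has at most $n$ components, and one of them contains infinitely many of our cycles. Any other component can be merged with this one, by exchanging the target of one of its $g_j$-edges with the target of a $g_j$-edge on one of these cycles. We thus obtain finitary permutations $\pi_i$ such that the $\pi_ig_i$ fix $o$ and generate a transitive group on $\Omega\setminus\{o\}$.

Let $E_0\supsetneq\{o\}$ be a finite set containing $o$ and the supports of the $\pi_i$. Let $E$ be a finite set containing the $|w|$-neighborhood of $E_0$, as well as paths in the new graph connecting the points of $E_0\setminus\{o\}$. Take a tower $T$ with even base modelled on $E$. Put $g_i'=(\pi_i)_Tg_i\in g_i\A(\G)$ and $Y=X\setminus\ran\tau_o$. Then $g_i'\in\F(\G|_Y)$.

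The element $w(g_1',\dots,g_n')$ is a product of conjugates of the $(\pi_i)_T^{\pm1}$ by words of length at most $|w|$ in the $g_i$. So it is a permutation of $T$, and a power of $w$ is a relation for the $g_i'$.

Let $\G'$ be the groupoid on $Y$ generated by the $g_i'$. It contains the germs of $\tau_q\tau_{q'}^{-1}$ for all $q,q'\in E_0\setminus\{o\}$. If we adjoin a single bisection $\tau_q\tau_o^{-1}$, we obtain the germs of all $(\pi_i)_T$ and $g_i$, hence all of $\G$. Adjoining it does not change the restriction to $Y$, so $\G'=\G|_Y$. Now apply Theorem \ref{extend} to the free group of rank $n$.
\end{proof}

A group containing $\A(\G)$ generates $\G$ and is not free. This gives the following.

\begin{cor}\label{general}
Let $\G$ be expansive and let $\A(\G)\leq\Gamma\leq\F(\G)$. Then $d(\Gamma)$ is the least $n\geq2$ for which $\Gamma$ contains $n$ elements that satisfy a relation, generate $\G$, and generate $\Gamma$ modulo $\A(\G)$.
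\end{cor}

\section{Cost}
We now construct generators of the groupoid. The device of packing many edges into one long cycle is taken from \cite{LM}.

\begin{lem}\label{pack}
Let $\G$ be expansive with comparison, and let $n>\cost(\G)$ be an integer. For any $f_1,\dots,f_n\in\F(\G)$ there exist $h_i\in f_i\A(\G)$ which generate $\G$ and satisfy a relation.
\end{lem}
\begin{proof}
Choose a finite $\Phi$ generating $\G$ and $0\leq\kappa<1$ with $\|\Phi\|_\mu\leq1+\kappa(n-1)$. Take $k\geq3$ with $k(k+1)\kappa<(k-1)(k-2)$. Cutting up the columns of a tall castle, we get a castle covering $X$ with heights $k$ and $k+1$. Number its levels from $0$, and let $B'$ be the set of bottom points. Then $\mu(B')\geq1/(k+1)$. Let $g_1$ permute each column cyclically upwards.

Let $B\subsetneq B'$ be a nonempty clopen set of very small measure, and let $\Psi$ be as in Lemma \ref{induce}. All choices below are made in a locally constant way. For $x\in B$, divide the edges of $\Psi$ starting at $x$ as evenly as possible into $n-1$ classes, indexed by $j=2,\dots,n$. Cut each class into groups of $k-1$ edges, filling up the last group with trivial germs at $x$. Add one more trivial germ at $x$ to each group. We obtain \emph{lists} of $k$ germs with source $x$.

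Let $D_j(y)$ be the number of entries with range $y$ in the lists of class $j$, and put $N_j(y)=\lceil D_j(y)/(k-2)\rceil$. By invariance of $\mu$,
\[ \int_BD_j\,d\mu\ \leq\ \frac{k\|\Psi\|_\mu}{(n-1)(k-1)}+2k\mu(B)\ \leq\ \frac{k\kappa}{k-1}+3k\mu(B). \]
Hence $\int_BN_j\,d\mu<1/(k+1)\leq\mu(B')$, provided that $B$ is small enough.

Fix $j$. By comparison, we can assign $N_j(y)$ points of $B'$ to each $y\in B$, by means of germs from $y$, so that no point is assigned twice. When $j=2$, we assign the remaining points of $B'$ to points of $B$ as well. To each list entry of class $j$ with range $y$, allot its own point in one of the levels $2,\dots,k-1$ of a column assigned to $y$. Let $g_j\in\F(\G)$ have the following cycles, realized by the germs just described, and be trivial elsewhere:
\begin{itemize}
\item for each list of class $j$, a cycle through the $k$ points allotted to its entries;
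\item for each $y\in B$, a cycle through $y$ and the points of level $1$ in the columns assigned to $y$.
\end{itemize}
The upward steps of $g_1$ and the cycles of the second kind generate the assignment germs. The cycles of the first kind then yield $\Psi$. Every column is linked to $B$ by $g_2$. So $g_1,\dots,g_n$ generate $\G$. They have finite order, and $g_2,\dots,g_n$ are trivial on $B'\setminus B$.

Choose disjoint nonempty clopen sets $V_1,\dots,V_n\subset B'\setminus B$. By Lemma \ref{small} there are $f_i'\in\F(\G|_{V_i})$ with $h_i=f_i'g_i\in f_i\A(\G)$. None of the steps used above is altered, so the $h_i$ generate $\G$. For a suitable $P\geq1$, the element $h_1^P$ is supported in the columns over $V_1$, and $h_2^P$ is supported in $V_2$. Thus $[h_1^P,h_2^P]=1$.
\end{proof}

\begin{lem}\label{lower}
Let $\G$ be expansive, and let $\Lambda$ be a free product of $n$ nontrivial cyclic groups of orders $m_i$. Suppose that $\G$ is principal or that all $m_i$ are infinite. If $\Lambda$ maps onto a group $\Gamma$ with $\A(\G)\leq\Gamma\leq\F(\G)$, then $\chi(\Lambda)>\cost(\G)$.
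\end{lem}
\begin{proof}
Since $\Gamma$ is not virtually cyclic, $\chi(\Lambda)>1$. Let $g_i$ be the image of $s_i$. If $m_i=\infty$, put $\beta_i=g_i$. Otherwise the period of $g_i$ is locally constant, because $\G$ is principal. In this case let $\beta_i$ be the restriction of $g_i$ to the complement of a clopen transversal for its orbits. Then $\Phi=(\beta_i)$ generates $\G$ and $\|\Phi\|_\mu\leq\chi(\Lambda)$. If some $g_i$ with $m_i<\infty$ has an orbit shorter than $m_i$, this inequality is strict uniformly in $\mu$, and we are done.

Suppose not. If the graph of $\Phi$ on a free orbit were a tree, then $\Lambda$ would act freely on this orbit. This is impossible, since $\A(\G)$ has nontrivial elements with fixed points there. So the graph has a simple cycle. Near the source of one edge of this cycle, the corresponding $\beta_i$ equals the product of the other edges. Hence a small nonempty clopen set can be deleted from $\dom\beta_i$ without changing the generated groupoid. This lowers $\|\Phi\|_\mu$ by a uniform amount.
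\end{proof}

We can now prove the two main theorems.

\begin{thm}\label{rank}
Let $\G$ be expansive with comparison. If $\A(\G)\leq\Gamma\leq\F(\G)$, then
\[ d(\Gamma)\ =\ \max\{\lfloor\cost(\G)\rfloor+1,\ d(\Gamma/\A(\G))\}. \]
\end{thm}
\begin{proof}
Lemma \ref{lower} shows that $d(\Gamma)$ is at least the right hand side $n$. If $n$ is finite, choose $f_1,\dots,f_n$ generating $\Gamma$ modulo $\A(\G)$. Apply Lemma \ref{pack} and then Theorem \ref{lift}.
\end{proof}

\begin{thm}\label{orders}
Let $\G$ be expansive with comparison, and let $m_1,\dots,m_n\geq2$ be integers. If
\[ \sum_{i=1}^n(1-1/m_i)\ >\ \cost(\G), \]
then $\A(\G)$ is generated by elements of orders $m_1,\dots,m_n$. The converse holds if $\G$ is principal.
\end{thm}
\begin{proof}
The converse is Lemma \ref{lower}. Let $\Lambda$ be the corresponding free product, and let $\Lambda_0$ be a free normal subgroup of finite index $D$. By the Euler characteristic formula, its rank is $r=1+D(\chi(\Lambda)-1)\geq2$.

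Cut the columns of a tall castle covering $X$ into blocks of $2D$ points, leaving between $1$ and $2D$ points of each column unused. This gives a tower $(\tau_a)_{a\in\Lambda/\Lambda_0}$ with even base $B$, whose levels cover a set $Y\neq X$ of measure uniformly as close to $1$ as we like. Since $\mu(B)=\mu(Y)/D$, Lemma \ref{induce} allows us to assume $\cost(\G|_B)<r$. By Lemma \ref{pack}, there is a non-injective homomorphism $\sigma:\Lambda_0\to\A(\G|_B)$ whose image generates $\G|_B$.

Choose coset representatives $\lambda_a$, and define the induced action on $Y$ by
\[ \rho(\lambda)\tau_a=\tau_{\lambda a}\,\sigma(\lambda_{\lambda a}^{-1}\lambda\lambda_a). \]
Its image generates $\G|_Y$, and lies in $\A(\G)$ because $B$ is even. The order of $\rho(s_i)$ is $m_i$. The kernel of $\rho$ is the intersection of the conjugates of $\ker\sigma$. These are finitely many nontrivial normal subgroups of the free group $\Lambda_0$, so $\rho$ is not injective. Theorem \ref{extend} completes the proof.
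\end{proof}

\section{Spread}
A group has \emph{infinite spread} if, for any finitely many nontrivial elements $g_1,\dots,g_k$, there is an element $h$ such that each pair $g_j,h$ generates it. It has \emph{infinite uniform spread} if $h$ can be found in a conjugacy class depending only on $k$.

\begin{thm}\label{spread}
Let $\G$ be expansive with comparison and $\cost(\G)=1$. For any $f\in\F(\G)$ and any nontrivial $g_1,\dots,g_k\in\F(\G)$, there exists $h\in f\A(\G)$ such that $\langle g_j,h\rangle\geq\A(\G)$ for all $j$. If $M(\G)$ is empty, $h$ can be found in an $\A(\G)$-conjugacy class depending only on $f$ and $k$.
\end{thm}
\begin{proof}
Every nonempty clopen set $B$ has $\cost(\G|_B)=1$ by Lemma \ref{induce}. By Lemmas \ref{pack}, \ref{closure} and \ref{code}, there are four bisections with
\begin{equation}\label{eq:four}
\B[B,\beta_1,\dots,\beta_4]=\B(B).
\end{equation}

\emph{The tower.} Fix a prime $p\geq11k$ and a free orbit $\Omega$. Each $g_j$ moves infinitely many points of $\Omega$. For each $j$, choose the following points moved by $g_j$: a set $J_j$ of four points, a set $J_j'$ of three points, two points $v_j,v_j'$, and four pairs $q_{ji},q_{ji}'$ with $1\leq i\leq4$. Choose also a set $J''$ of $p-11k$ further points. We require the balls of radius $2$ about all these points, in the Schreier graph of $g_1,\dots,g_k$, to be pairwise disjoint. Let $E\subset\Omega$ be a finite set containing these balls, whose cardinality depends only on $k$. Put
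\[ S=J''\cup\bigcup_j(J_j\cup g_jJ_j\cup J_j'),\qquad Z=\{v_1,\dots,v_k\},\qquad Z'=\{v_1',\dots,v_k'\}, \]
and $R=E\setminus(S\cup Z\cup Z')$. Note that $|S|=p$.

Take a tower $T=(\tau_q)_{q\in E}$ modelled on $E$, with small base $B$, and choose $\beta_i$ as in \eqref{eq:four}. For each pair $(q,q')=(q_{ji},q_{ji}')$, let $t$ exchange $\tau_qx$ with $\tau_{q'}\beta_ix$ for $x\in\dom\beta_i$. Redefine $\tau_{g_jq}=g_jt\tau_q$ and $\tau_{g_jq'}=g_jt\tau_{q'}$. Then $T$ is still a tower, and
\begin{equation}\label{eq:read}
\tau_{g_jq'}^{-1}\,g_j\,\tau_q=\beta_i.
\end{equation}
The identity $g_j\tau_q=\tau_{g_jq}$ remains true for all $j$ and all $q\in S\cup Z\cup Z'$.

\emph{The element $h$.} Extend $T$ to a castle covering $X$ in which each column has at least one additional point. Order each of $S,Z,Z',R$. Let $h_0$ have four cycles in each column:
\begin{itemize}
\item one through $S$, and one through $Z$;
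\item one through $Z'$ followed by at most one of the additional points;
\item one through $R$ followed by the remaining additional points.
\end{itemize}
We can arrange that the last cycle, and hence every cycle other than $S$, has length prime to $p$. By Lemma \ref{small}, there is $f'$ supported in the level $v_1$ with $h=f'h_0\in f\A(\G)$. A suitable power $h^P$ is a $p$-cycle on the levels $S$, acts on each of the levels $Z$ by one and the same element of $\F(\G|_B)$, and is trivial elsewhere.

\emph{Generation.} Fix $j$, and put $g=g_j$, $H=\langle g,h\rangle$ and $I=S\cup gS$. The set $Z\cup gZ$ is disjoint from $I$, and $h^P$ commutes with $gh^Pg^{-1}$ on its levels. On $I$ these two elements act as $p$-cycles with overlapping supports. We have $p+3\leq|I|<2p$, because $gJ_j'$ misses $S$. A transitive group of degree less than $2p$ containing a $p$-cycle is primitive. By Jordan's theorem \cite[Theorem 3.3E]{DM}, a primitive group of degree at least $p+3$ with a $p$-cycle contains the alternating group. Taking the commutator subgroup, we get $\Alt((\tau_q)_{q\in I})\leq H$. This is hypothesis (1) of Proposition \ref{criterion}, and hypothesis (2) holds with $J=J_j$.

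Fix $o\in J_j$ and put $\cS=\B[H\cup\{\ran\tau_o\}]$. The element $h$ links consecutive levels of $S$ and of $R$, and $g$ sends $J_j'\subset S$ into $R$. So $\tau_q\tau_o^{-1}\in\cS$ for all $q\in S\cup R$. By \eqref{eq:read} and \eqref{eq:four}, $\cS$ contains $\B(\ran\tau_o)$. Since $gv_j$ and $gv_j'$ belong to $R$, every $H$-orbit meets $\ran\tau_o$. Lemma \ref{closure} (2) gives $\cS=\B(X)$. Thus $H\geq\A(\G)$.

\emph{The conjugacy class.} Suppose that $M(\G)$ is empty, so that every nonempty clopen set contains a copy of every clopen set. The sizes of $S,Z,Z',R$ depend only on $k$. Fix in advance any tower $T^0$ with $|E|$ levels and a castle extending it as above. Let $\sigma\in f\A(\G)$ be built from them by the recipe for $h$. Given $g_1,\dots,g_k$, we may take the base of $T$ to be a copy of the base of $T^0$, so small that the levels of $T$ and $T^0$ do not cover $X$. By Lemma \ref{parity} (2), some $a\in\A(\G)$ carries $T^0$ onto $T$ level by level. Then $h=a\sigma a^{-1}$ has the required form.
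\end{proof}

\begin{cor}\label{spreadcor}
Let $\G$ be as in the theorem, and let $\A(\G)\leq\Gamma\leq\F(\G)$. Then $\Gamma$ has infinite spread if and only if $\Gamma/\A(\G)$ is cyclic.
\end{cor}
\begin{proof}
For sufficiency, let $f$ generate $\Gamma$ modulo $\A(\G)$. For necessity, take $g_1\in\A(\G)$.
\end{proof}

Recall that a group of homeomorphisms of $X$ is \emph{vigorous} if, for every clopen set $U$ and all nonempty clopen sets $V,V'\subsetneq U$, some element supported in $U$ maps $V$ into $V'$.

\begin{cor}
Every finitely generated simple vigorous group has infinite uniform spread. In particular, this holds for Thompson's group $V$.
\end{cor}
\begin{proof}
Let $\Gamma$ be such a group and let $\G$ be its groupoid of germs. By vigor, $\G$ is minimal, has no invariant probability measure and has comparison. A simple vigorous group contains the $3$-cycles of all towers made of restrictions of its elements; see \cite[Theorem 4.18 and Lemma 5.12]{BEH} or \cite[Section 2]{BDHH}. Hence $\A(\G)\leq\Gamma$, and simplicity gives $\Gamma=\A(\G)$. So $\G$ is expansive, and Theorem \ref{spread} applies.
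\end{proof}

\section{Examples}
\begin{exm}
Let $(X,\phi)$ be an infinite minimal subshift. Its groupoid $\G$ is principal and expansive, and has comparison. It is generated by $\phi$, so its cost is one. Let $[[\phi]]_0$ be the kernel of the index map. By \cite[Section 4]{M1}, the group $D([[\phi]])=D([[\phi]]_0)$ is simple, and so it equals $\A(\G)$. Its quotients in $[[\phi]]_0$ and $[[\phi]]$ are $K^0(X,\phi)\otimes\Z_2$ and $\Z\oplus(K^0(X,\phi)\otimes\Z_2)$ respectively. Put $r=\dim_{\Z_2}K^0(X,\phi)\otimes\Z_2$. Our theorems give the following.
\begin{enumerate}
\item For all $m\geq2$ and $m'\geq3$, the group $D([[\phi]])$ is generated by an element of order $m$ and an element of order $m'$. It is also generated by three involutions, and it has infinite spread.
\item $d([[\phi]]_0)=\max\{2,r\}$ and $d([[\phi]])=\max\{2,r+1\}$.
\item $[[\phi]]$ has infinite spread if and only if $K^0(X,\phi)$ is $2$-divisible.
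\end{enumerate}
For the substitution $0\mapsto0011$, $1\mapsto0101$ we have $r=0$. So the four generators of $[[\phi]]_0$ and the three generators of $[[\phi]]$ in \cite[Example 6.1]{M1} can both be replaced by two. For Sturmian shifts we have $r=2$, and we recover the value $d([[\phi]])=3$ of \cite[Example 6.2]{M1}.
\end{exm}

\begin{exm}
Let $\G$ come from a free minimal subshift over an infinite finitely generated amenable group. It has comparison by \cite{GL}, and is therefore almost finite by \cite{KS}. This means that $X$ is covered by castles whose columns are arbitrarily good F\o lner sets. The upward steps of such a castle have total measure less than one. The edges of the Schreier graph between different columns have uniformly small measure. Together they generate $\G$, so $\cost(\G)=1$. Thus assertion (1) of the previous example holds for $\A(\G)$.
\end{exm}

\begin{exm}
We show that the cost term cannot be omitted, using a Toeplitz subshift over the free group $F_n$, $n\geq2$. Let $K$ be a metrizable profinite group containing $F_n$ as a dense subgroup. Let $K=K_0\supsetneq K_1\supsetneq\cdots$ be open normal subgroups with trivial intersection, and put $O=\bigcup_j(K_{2j}\setminus K_{2j+1})$. Both $O$ and the interior of its complement accumulate at $1$, which is their only boundary point. Let $X$ be obtained from $K$ by splitting each $\gamma\in F_n$ into two points, so that $\gamma O$ extends to a clopen set containing just one of them.

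The left action of $F_n$ on $X$ is free and minimal, and Haar measure gives its only invariant probability measure. It is a subshift, since the translates of $O$ separate points. Every clopen subset of $X$ lies between the preimages of two clopen subsets of $K$ of almost the same measure. As $F_n$ permutes the cosets of each $K_j$ transitively, comparison follows.

The free generators give $\cost(\G)\leq n$. Gaboriau's theorem \cite{Ga} that free probability measure preserving actions of $F_n$ have cost $n$ gives the reverse inequality. Therefore
\[ d(\A(\G))=n+1, \]
and the least number of involutions generating $\A(\G)$ is $2n+1$. So every integer greater than one is the least number of generators of some alternating full group. Simple groups with any prescribed such number were constructed earlier, by other means, by Osin and Thom \cite{OT}.
\end{exm}

\end{document}
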